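# The Polynomial-Time Sample Complexity of Private Regression for Every δ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $(\varepsilon,\delta)$-differentially private linear regression with Gaussian covariates of unknown covariance. Anderson, Bakshi, Majid and Tiegel reach prediction error $\alpha$ in polynomial time from about $d^2/\alpha^2+d/(\alpha\varepsilon)$ samples. Put $\bar\ell=\min\{\log(1/\delta),d\}$. We show that, up to logarithmic factors,
$$\frac d{\alpha^2}+\frac d{\alpha\varepsilon}+\Big(\frac{d\bar\ell}{\varepsilon}\Big)^{2/3}+\Big(\frac d{\alpha\varepsilon}\Big)^{6/7}\Big(\frac{\bar\ell}\alpha\Big)^{2/7}$$
samples suffice, for all $\alpha,\varepsilon\le1$ and all $\delta\ge 0$. Under a low-degree hardness hypothesis, every polynomial-time algorithm needs this many, even on uncorrupted data and at constant failure probability. Thus efficiency costs only logarithmic factors until $\log(1/\delta)$ reaches $\sqrt d$, and we determine its cost beyond that point. The algorithm also tolerates adversarial outliers.

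The upper bound uses an exponential mechanism whose level sets grow very slowly in mean width. To control that growth, we take square roots inside constant-degree sum-of-squares proofs by means of expander walks.

## 1 Introduction

Least-squares regression in $d$ dimensions has prediction error $\alpha$ once there are about $d/\alpha^2$ samples, whatever the covariance of the covariates. With unlimited computation, differential privacy adds roughly $d/(\alpha\varepsilon)$ samples [LKO22, AUZ23].

Efficient algorithms have needed more. Brown et al. [BHH+24] keep the dependence on $d$ linear, but multiply it by powers of $\log(1/\delta)$ and by $1/\varepsilon^2$. Anderson, Bakshi, Majid and Tiegel [ABMT25] obtain the optimal privacy terms, including for $\delta=0$, but pay $d^2/\alpha^2$. Their evidence that $d^2$ is necessary applies when both $\delta$ and the failure probability are $2^{-\Omega(n)}$. This leaves the following question.

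> *For a given accuracy and a given privacy level $(\varepsilon,\delta)$, how many samples does a polynomial-time algorithm need?*

### 1.1 Our Results

An algorithm $\mathcal M$ is *$(\varepsilon,\delta)$-DP* if $\Pr[\mathcal M(Z)\in U]\le e^\varepsilon\Pr[\mathcal M(Z')\in U]+\delta$ for all events $U$ and all datasets $Z,Z'$ at Hamming distance one.

**Problem 1.1 (Robust regression).** A vector $\theta\in\mathbb R^d$ with $\|\theta\|\le R$ and a covariance $\Sigma\preceq LI$ are unknown. We draw $n$ independent pairs with $x_i\sim N(0,\Sigma)$ and $y_i=x_i^\top\theta+\zeta_i$. The noise $\zeta_i$ is an independent centered Gaussian of unknown variance at most $1$. An adversary sees the sample and replaces up to $\eta n$ pairs. The *error* of an estimate $\hat\theta$ is $\|\Sigma^{1/2}(\hat\theta-\theta)\|$, the square root of its excess prediction risk.

Throughout, $\alpha,\varepsilon\in(0,1]$, $\delta\in[0,1/2]$, and
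$$\ell=\min\{\log(1/\delta),\ d\log(2+R\sqrt L)\},\qquad \bar\ell=\min\{\ell,d\}.$$

**Theorem 1.2 (Private regression; full version in Theorem 5.1).** Let $\eta=0$. There is an $(\varepsilon,\delta)$-DP algorithm, running in time $\mathrm{poly}(n,\log(2+R\sqrt L))$, that has error at most $\alpha$ with probability $0.99$ whenever
$$n\ge\tilde\Omega\left(\frac d{\alpha^2}+\frac d{\alpha\varepsilon}+\frac\ell\varepsilon+\Big(\frac{d\ell}\varepsilon\Big)^{2/3}+\Big(\frac d{\alpha\varepsilon}\Big)^{6/7}\Big(\frac{\bar\ell}\alpha\Big)^{2/7}\right).\tag{1}$$

The first two terms are information-theoretically necessary in the usual range of $\delta$; see [ABMT25, Appendix C] and [CWZ21]. They dominate (1) when $\log(1/\delta)\le\sqrt d$. We show that the last two terms are the cost of efficiency.

**Theorem 1.3 (Matching lower bound).** Assume Hypothesis B.2. Let $d\to\infty$ with $1/\alpha,1/\varepsilon\le d^{O(1)}$, and put
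$$N_0=\frac d{\alpha^2}+\frac d{\alpha\varepsilon},\qquad N=\max\left\{\Big(\frac{d\bar\ell}\varepsilon\Big)^{2/3},\ \Big(\frac d{\alpha\varepsilon}\Big)^{6/7}\Big(\frac{\bar\ell}\alpha\Big)^{2/7}\right\}.$$
Suppose $N\ge N_0\log^{20}d$. Then no polynomial-time $(\varepsilon,\delta)$-DP algorithm has error at most $\alpha$ with probability $0.99$ from $N/\log^{10}d$ samples, even for $\eta=0$, $L=1$ and $R=N^2$.

Both terms of $N$ matter. For constant $\alpha$ and $\varepsilon$ the sample complexity is $\tilde\Theta(d+(d\bar\ell)^{2/3})$. For sufficiently small $\alpha=\varepsilon$ it is $\tilde\Theta((d+d^{6/7}\bar\ell^{2/7})/\alpha^2)$.

| Paper | Samples, up to logarithms | Poly-time? | Privacy |
|---|---|---|---|
| [LKO22] | $\frac d{\alpha^2}+\frac{d+\log(1/\delta)}{\alpha\varepsilon}$ | No | $\delta>0$ |
| [BHH+24] | $\frac d{\alpha^2}+\frac{d\sqrt{\log(1/\delta)}}{\alpha\varepsilon}+\frac{d\log^2(1/\delta)}{\varepsilon^2}$ | Yes | $\delta>0$ |
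| [ABMT25] | $\frac{d^2}{\alpha^2}+\frac d{\alpha\varepsilon}+\frac\ell\varepsilon$ | Yes | $\delta\ge0$ |
| Theorem 1.2 | $\frac d{\alpha^2}+\frac d{\alpha\varepsilon}$ | Yes | $\delta\ge e^{-\sqrt d}$ |
| Theorem 1.2 | bound (1) | Yes | $\delta\ge0$ |

**Outliers and confidence.** Theorem 5.1 allows a corruption rate $\eta$ and a failure probability $\beta$. Up to powers of $\log n$, it implies the regression theorem of [ABMT25]. It also replaces their term $\log^2(1/\beta)/\alpha^2$ by $\log(1/\beta)/\alpha^2$, an improvement they anticipated. When $\eta n\ge d/\varepsilon$, their term $d^2/\alpha^2$ becomes $d/\alpha^2+\eta^2d^2+\eta^6d^2/\alpha^8$, and Proposition B.3 gives the matching lower bound.

**Remark 1.4 (On optimality).** The bounds match up to powers of $\log n$ and $\log(2+R\sqrt L)$, at constant $\beta$. Three qualifications apply.

- The computational lower bounds are conditional. The low-degree estimate behind the hypothesis is proved in Lemma B.1.
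- Our bounds hide powers of $\log n$, whereas [ABMT25] hides only powers of $\log(1/\alpha)$ and $\log(1/\eta)$. In particular, we need $\eta\le1/\mathrm{polylog}\,n$.
- With outliers, we do not prove a matching lower bound in the range $\bar\ell+\sqrt d\ll\varepsilon\eta n\ll d$.

## 2 Technical Overview

**Slowly growing level sets.** Following [HKMN23, ABMT25], we use nested convex sets $S_j$. The set $S_j$ relaxes the set of answers that become plausible after $j$ records are changed. The usual analysis shows that these sets have the same radius up to a constant factor. The volume ratio is then $e^{O(d)}$, so the relaxation must withstand $d/\varepsilon$ changes.

Approximate privacy only requires looking $k\approx\log(1/\delta)/\varepsilon$ levels deep. To stop there, however, the volume ratio must be $e^{O(\varepsilon k)}$. The sets must therefore have the same size up to a factor $1+\lambda$, where $\lambda=\varepsilon k/d$ may be as small as $d^{-1/2}$.

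We compare mean widths and apply Urysohn's inequality. A plausible answer has the form $\theta'+\alpha z$. Here $\theta'$ is the least-squares solution of a modified dataset, and $z$ is a unit vector that has small inner product with every covariate of that dataset.

Fix a random direction $g$. Inserted records can move $\theta'$ far along $g$ only if they correlate with $g$, and this forces $z$ away from $g$. Suppose that any fraction $\rho=k/n$ of the records certifiably carries at most a fraction $\Gamma$ of the variance in any direction. The net gain along $g$ is then roughly
$$\rho+\sqrt{\rho\Gamma}\,\|g-z\|-\alpha\|g-z\|^2\ \le\ \rho+\rho\Gamma/\alpha .$$
We need this to be at most $\alpha\lambda$. With $\Gamma\approx(\rho^2d^2/n)^{1/4}$, this condition gives the second and fifth terms of (1). The condition $\Gamma<1$ gives the fourth.

**Square roots in sum-of-squares.** When $n\gg d^2$, our direct certificate gives only $\Gamma\approx\sqrt\rho$. The fourth-moment comparison of [KMZ22, ABMT25] does better in a fixed direction, but $g-z$ is an indeterminate. We add a mixed fourth-moment constraint that makes the comparison work in this direction.

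The result is an inequality $Y^2\le Q^2+\vartheta^2$ between polynomials, and we need its square root. We add polynomially many variables that record hashes of $z$ along expander walks. They provide constant-degree multipliers that locate the scale of $Q$. At each scale, Cauchy–Schwarz takes the root.

**Lower bound.** We plant about $\bar\ell/\varepsilon$ records that shift the apparent regression vector along a hidden direction $v$. We arrange that the remaining records reveal almost nothing about $v$. A private algorithm then cannot follow the shift, so its output is displaced from the apparent solution along $v$. This displacement solves a detection problem that is hard for low-degree polynomials.

## 3 Related Work

**Private estimation.** The closest work is [ABMT25], which builds on the sum-of-squares exponential mechanism of [HKMN23]. We reuse their sensitivity argument and the gradient constraint of [BP21]. Lemma 5.3(b) adapts the fixed-direction argument of [KMZ22, ABMT25]. Guarding a truncated exponential mechanism by propose-test-release [DL09] is due to [BGS+21], and a test based on volumes appears in [AJRV23]. Our passage to $\delta=0$ by mixing with a uniform output is standard; see [LWMW25].

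**Subquadratic robust estimation.** Diakonikolas, Hopkins, Pensia and Tiegel [DHPT25] certify sparse singular values using Schatten norms and graph matrices. Property (G2) in Appendix A is a version of their bound, proved by their method.

**Computational lower bounds.** Adil, Błasiok, Chen and Sridharan [ABCS26] prove a low-degree lower bound of order $\eta^2d^2$ for ill-conditioned robust regression. Like [DHPT25], they derive consequences for privacy from the fact that privacy implies robustness [GH22]. That implication needs failure probability about $e^{-\varepsilon k}$ to handle $k$ outliers, and our reduction avoids this requirement. Our hard instances match moments conditionally on the label, as in [DKS19].

## 4 Preliminaries

### 4.1 Notation

For $a\in\mathbb R^n$, write $\langle a\rangle=\frac1n\sum_ia_i$. Products and powers of such vectors are coordinatewise. The letter $C$ denotes a sufficiently large absolute constant, which may differ between occurrences. The symbols $\lesssim$, $\tilde O$ and $\tilde\Omega$ hide absolute powers of $\log n$.

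### 4.2 Sum-of-Squares Background

The indeterminates $t_1,\dots,t_n$ are Boolean: polynomials are reduced modulo $t_i^2=t_i$. We put $w_i=1-t_i$.

An inequality $p\ge0$ is *$\varrho$-certified* if $p=\sigma_0+(\varrho-\langle t\rangle)\sigma_1$ for sums of squares $\sigma_0,\sigma_1$ of constant degree. When equations are in force, constant-degree multiples of them may be added. Certified inequalities can be added and multiplied. They include Cauchy–Schwarz, operator-norm bounds on quadratic forms, and $\langle tv^2\rangle^2\le\varrho\langle tv^4\rangle$.

We also use the Selector Lemma of [ABMT25]. If the $\varrho n$ largest of the nonnegative numbers $a_i$ sum to at most $S$, then $\sum_it_ia_i\le S$ is $\varrho$-certified.

A *pseudo-expectation* is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $D$ with $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}p^2\ge0$. Here $D$ is a large even constant. It satisfies $q\ge0$ if $\tilde{\mathbb E}qp^2\ge0$, and $q=0$ if $\tilde{\mathbb E}qp=0$, for all $p$ of admissible degree. It respects every inequality certified from constraints that it satisfies. If $\pi\ge0$ is such an inequality, then $(\tilde{\mathbb E}\pi pq)^2\le\tilde{\mathbb E}\pi p^2\cdot\tilde{\mathbb E}\pi q^2$.

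### 4.3 From Nested Densities to Privacy

**Fact 4.1 ([LV06], with a starting point from [GLS88]).** Let $F$ be convex and $M$-Lipschitz on $\Theta=[-B,B]^d$. One can sample from the density proportional to $e^{-F}$ within total variation $\zeta$. One can also estimate $\int e^{-F}$ within a factor $e^{\pm\gamma}$ with probability $1-\zeta$. The running time, the number of evaluations of $F$, and their precision in bits are $\mathrm{poly}(d,\log(MB),1/\gamma,\log(1/\zeta))$.

Let $k\le K$ be integers, with $K$ even and $\varepsilon k\ge C\log(K/\beta)$. Suppose each dataset $Z$ determines functions $f^Z_j:\Theta\to(0,1]$, for $k\le j\le7K$, such that
$$f_j^Z\le f_{j+1}^{Z'}\quad\text{whenever $Z$ and $Z'$ are at distance at most one.}\tag{2}$$
Write $V_j^Z=\int f_j^Z$.

**Algorithm 4.2.**

1. Compute estimates $\hat V_j$ with $|\log\hat V_j-\log V_j^Z|\le1/(4K)$.
2. Draw $h\in\{0,\dots,K\}$ with probability proportional to $e^{-\varepsilon|h-K/2|}$. If $\log(\hat V_{5K+h}/\hat V_{3K-h})>\varepsilon K-h/K$, output $0$.
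3. Otherwise draw $j\in\{k,\dots,5K\}$ with probability proportional to $e^{-\varepsilon j}\hat V_j$, and output a sample from $f_j^Z/V_j^Z$.

**Lemma 4.3.** Let $\delta_0=e^{-\varepsilon K/2}$. Algorithm 4.2 is $(C\varepsilon,C\delta_0)$-DP, even if estimation and sampling fail with probability $\delta_0$.

Suppose moreover that $Z$ is within distance $k$ of a dataset $Z^*$ with $V^{Z^*}_{7K}\le e^{\varepsilon k/2}V_k^{Z^*}$. Then the output lies in any given set $U$ with probability at most
$$\beta+12ke^{\varepsilon k}\int_Uf^{Z^*}_{7k}\Big/V_k^{Z^*}.$$

*Proof.* Fix neighbors $Z,Z'$ and any valid estimates for each. By (2), if $Z$ passes the test at $h\ge1$, then $Z'$ passes at $h-1$: the threshold rises by $1/K$, which covers the four estimation errors. Likewise, if $Z$ fails at $h<K$, then $Z'$ fails at $h+1$. So the outcome of the test is $(\varepsilon,\delta_0)$-DP.

If $Z$ passes at no $h\ge1$, it reaches step 3 with probability at most $\delta_0$. Otherwise both datasets pass at some $h$, so both satisfy $V_{5K}\le e^{\varepsilon K+1}V_{3K}$. Put $F^Z=\sum_{j=k}^{5K}e^{-\varepsilon j}f^Z_j$. For both datasets, the last summand carries at most a $\delta_0$ fraction of the integral. By (2),
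$$F^Z\le e^\varepsilon F^{Z'}+e^{-5\varepsilon K}f^Z_{5K},$$
and the same holds with $Z$ and $Z'$ exchanged. Hence $(1-\delta_0)\int F^{Z'}\le e^\varepsilon\int F^Z$, and the normalized densities are $(2\varepsilon,C\delta_0)$-indistinguishable. Using $\hat V_j$ in place of $V_j$ changes them by a factor $e^{\pm1/(2K)}$, and $1/K\le\varepsilon$. This proves privacy.

For the second claim, (2) gives $V^Z_{6K}\le V_{7K}^{Z^*}$ and $V^Z_{2k}\ge V_k^{Z^*}$. So the test passes at every $h$. Level $j$ is chosen with probability at most $2e^{-\varepsilon(j-2k)}V^Z_j/V^{Z^*}_k$. The levels above $6k$ therefore have total probability at most $10Ke^{-3\varepsilon k}$. On the remaining levels, $f_j^Z\le f_{7k}^{Z^*}$. Summing gives the bound. ∎

## 5 Private and Robust Regression

**Theorem 5.1 (Full version of Theorem 1.2).** In Problem 1.1, let $\beta\in(0,1/2)$ and put
$$b=\log\frac n\beta,\qquad\rho_0=\eta+\frac{d+b}{\varepsilon n},\qquad\rho_1=\eta+\frac{\ell+b}{\varepsilon n}.$$
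Suppose $\rho_0+\rho_1+\rho_1^2d^2/n\le\log^{-C}n$. There is an $(\varepsilon,\delta)$-DP algorithm, running in time $\mathrm{poly}(n,\log(2+R\sqrt L))$, whose output satisfies, with probability $1-\beta$,
$$\|\Sigma^{1/2}(\hat\theta-\theta)\|\lesssim\sqrt{\frac{d+b}n}+\rho_0+\sqrt{\rho_0}\left(\frac{\min\{\rho_0,\rho_1\}^2d^2}n\right)^{1/8}.\tag{3}$$

Setting $\eta=0$ and solving for $n$ gives Theorem 1.2. The last term of (3) is at most $\rho_0+d/\sqrt n$, which recovers the bound of [ABMT25].

Until the end of Section 5.1 we assume $\delta>0$ and take $\ell=\log(1/\delta)$.

**Preprocessing.** Rescale so that $R=1$, which replaces $L$ by $R^2L$. Add independent $N(0,I/n^2)$ noise to each covariate. The uncorrupted pairs then follow a Gaussian linear model with covariance $\Sigma_+=\Sigma+I/n^2$, parameter $\theta_+=\Sigma_+^{-1}\Sigma\theta$, and noise variance at most $2$. Since $\|\Sigma^{1/2}(\theta_+-\theta)\|\le1/n$, it suffices to estimate $\theta_+$. Finally, replace each record of norm larger than $B_0=n^2(1+L)$ by zero.

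**Parameters.** Rounding to even integers, set
$$K=C\Big(\eta n+\frac{\ell+\sqrt d+b}\varepsilon\Big),\qquad k=\min\Big\{K,\ C\Big(\eta n+\frac{d\log n+b}\varepsilon\Big)\Big\}.$$
Then set, with each $C$ large compared with the earlier ones,
$$\rho=\frac{7k}n,\qquad\lambda=\min\Big\{1,\frac{\varepsilon k}d\Big\},\qquad\tau=C\log n,\qquad\kappa=\frac{d+\sqrt b}{\sqrt n}\log^Cn,$$
$$\Delta(\varrho)=\Big(\frac dn+\sqrt\varrho\,\Big(1+\frac{d^2}n\Big)^{1/4}\Big)\log^Cn,\qquad\Gamma=\frac dn+\rho+\sqrt{\rho\kappa},$$
$$\alpha=\Big(\sqrt{\frac{d+b}n}+\frac\rho\lambda+\sqrt{\frac{\rho\Gamma}\lambda}\Big)\log^Cn.$$

We have $\rho/\lambda\lesssim\rho_0$ and $\rho\lesssim\min\{\rho_0,\rho_1\}+\rho_0/\sqrt d$. Together with $\rho_0^{3/2}((d+b)/n)^{1/4}\le\rho_0^2+(d+b)/n$, this shows that $\alpha$ obeys the bound (3). The hypothesis of the theorem gives $\alpha\le1$ and $\Delta(7K/n)\le1/2$. Note also that $\Delta(\rho)\lesssim\Gamma$ when $\kappa>1$.

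**The constraint system.** The variables are a dataset $(X',y')$, vectors $\theta',z\in\mathbb R^d$, and auxiliary variables. Write $r=y'-X'\theta'$ and $s=X'z$. The system $\mathcal A$ requires the following.

- **(A1)** $X'^\top r=0$.
- **(A2)** For $\varrho\in\{\rho,7K/n\}$, the inequalities
$$\langle tr^2\rangle\le\varrho\tau^2,\qquad\langle t(X'u)^2\rangle\le\Delta(\varrho)\langle w(X'u)^2\rangle$$
are $\varrho$-certified in fresh indeterminates $t,u$.
- **(A3)** $\langle s^2\rangle=1$, and $s_i^2\le\tau^2$ for all $i$.
- **(A4)** If $\kappa\le1$, then the following is certified in a fresh indeterminate $u$, with $v=X'u$:
$$\langle v^4+2sv^3\rangle\le3\langle v^2\rangle\langle v^2+2sv\rangle+\kappa\big(\langle v^2\rangle^2+\lambda^2\big).$$
- **(A5)** If $\kappa\le1$, then the rounding and hashing equations of Section 5.3 hold. These can be satisfied for every $s\in[-\tau,\tau]^n$.

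As usual, a certificate is encoded by variables for the coefficients of its squares, and an inequality by a squared slack variable. Thus $\mathcal A$ consists of $n^{O(1)}$ equations of constant degree. It does not depend on the data.

**Feasibility.** For a dataset $Z^*=(X^*,y^*)$, let $\theta_{LS}$ be its least-squares solution and $r^*$ its residual vector. Define the inner product $(u,v)_*=\langle(X^*u)(X^*v)\rangle$. A vector $g$ is *typical* if (A3) and (A4) hold with $X'=X^*$ and $z=g$. If $g$ is typical, then so is $-g$.

We call $Z^*$ *regular* if it has the following properties.

- **(R1)** All records have norm at most $B_0$. Also $\frac12\Sigma_+\preceq\frac1nX^{*\top}X^*\preceq2\Sigma_+$ and $\|\theta_{LS}-\theta_+\|_*\le\alpha$.
- **(R2)** Condition (A2) holds for $X^*$ and $r^*$.
- **(R3)** All but an $n^{-2}$ fraction of the unit sphere of $\|\cdot\|_*$ is typical.
- **(R4)** $\langle\min\{(X^*g)^4,\tau^4\}\rangle\ge3-\kappa$ whenever $\|g\|_*=1$.

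**Lemma 5.2.** With probability $1-\beta$, the preprocessed input is within distance $k$ of a regular dataset.

We prove this in Appendix A. The main technical lemma is the following.

**Lemma 5.3 (Radius and width).** Let $Z^*$ be regular. Let $\tilde{\mathbb E}$ satisfy $\mathcal A$, the inequality $\langle t\rangle\le\varrho$, and the equations $w_i(x_i'-x_i^*)=0$ and $w_i(y_i'-y_i^*)=0$. Put $\bar\theta=\tilde{\mathbb E}[\theta'+\alpha z]-\theta_{LS}$.

- **(a)** If $\varrho=7K/n$, then $\|\bar\theta\|_*\le3$.
- **(b)** If $\varrho=\rho$, then $\|\bar\theta\|_*\le3\alpha$.
- **(c)** If $\varrho=\rho$ and $g$ is typical, then $(g,\bar\theta)_*\le\alpha(1+\lambda/8)$.

### 5.1 The Score Function and the Proof of Theorem 5.1

Let $B=B_0^C$, $M=B^C$ and $\Theta=[-B,B]^d$. Let $\omega$ be the vector of all variables of $\mathcal A$. Let $\mathcal C_j$ be the set of pseudo-expectations in $(t,\omega)$ that satisfy $\sum_it_i\le j$ and $\|\omega\|^2\le B^2$. For $Z=(x_i,y_i)_i$ and $\theta\in\Theta$, define
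$$\phi_j^Z(\theta)=\min_{\tilde{\mathbb E}\in\mathcal C_j}\Big\{\tilde{\mathbb E}\Big[\sum_{(p=0)\in\mathcal A}p^2+\sum_iw_i\|(x_i',y_i')-(x_i,y_i)\|^2\Big]+\big\|\tilde{\mathbb E}[\theta'+\alpha z]-\theta\big\|\Big\}.$$
We run Algorithm 4.2 with $f^Z_j=\exp(-M\phi_j^Z)$.

**Efficient computability.** The function $\phi_j^Z$ is convex and $1$-Lipschitz. The set $\mathcal C_j$ is a bounded spectrahedron. The uniform measure on $\{t:\sum_it_i\le D\}\times[-1,1]^{\dim\omega}$ lies in its interior, because its moment matrices have least eigenvalue $n^{-O(1)}$. So the ellipsoid method evaluates $\phi_j^Z$ to any polynomial number of bits, and Fact 4.1 applies.

**Bounded sensitivity.** Let $Z'$ agree with $Z$ outside record $i$. Given $\tilde{\mathbb E}\in\mathcal C_j$, define $\tilde{\mathbb E}'p=\tilde{\mathbb E}[p|_{t_i=1}]$. The substitution turns $j+1-\sum t$ into $(j-\sum t)+t_i$, so $\tilde{\mathbb E}'\in\mathcal C_{j+1}$. It removes the $i$-th data term from the objective and leaves the other terms unchanged. This proves (2), and Lemma 4.3 gives privacy.

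**Approximate solutions.** Let $Z^*$ be the dataset from Lemma 5.2, and let $S_j=\{\phi_j^{Z^*}\le M^{-1/2}\}$. A point of $S_j$ has a witness with $\tilde{\mathbb E}p^2\le M^{-1/2}$ for each equation $p=0$ assumed in Lemma 5.3.

The proof of that lemma uses each equation with multipliers $p'$ of constant degree and with coefficients at most $B^{O(1)}$. For these, Cauchy–Schwarz gives $|\tilde{\mathbb E}pp'|\le B^{O(1)}M^{-1/4}$. There are polynomially many such uses, and roots are nested only to constant depth. Hence the conclusions of Lemma 5.3 hold on $S_{7K}$ and $S_{7k}$ up to an additive $B^{O(1)}M^{-\Omega(1)}\le n^{-3}$.

**Volume.** Let $V$ be the volume of the $\|\cdot\|_*$-ball of radius $\alpha$. For typical $g$, the assignments $t=0$, $(X',y')=Z^*$, $\theta'=\theta_{LS}$, $z=\pm g$ extend to exact solutions. These solutions have norm at most $B$. Indeed, integrating a certificate against a uniform measure as above bounds the coefficients of its squares by $B_0^{O(1)}$.

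Mixing the two solutions shows that $\phi_k^{Z^*}$ vanishes on the segment between $\theta_{LS}\pm\alpha g$. By (R3), $V_k^{Z^*}\ge V/2$.

Next we show that $\mathrm{vol}(S_{7K})\le e^{\varepsilon k/4}V$.

- If $k<K$, then $\varepsilon k\ge Cd\log n$. Part (a) gives $\mathrm{vol}(S_{7K})\le(4/\alpha)^dV$, which suffices because $\alpha\ge n^{-1/2}$.
- If $k=K$, we use Urysohn's inequality: a convex body whose support function has spherical mean $h$ has at most the volume of a ball of radius $h$. By (b), (c) and (R3), the mean for $S_{7k}-\theta_{LS}$ is at most $\alpha(1+\lambda/4)$. So the volume is at most $e^{\lambda d/4}V\le e^{\varepsilon k/4}V$.

Outside $S_j$ we have $f_j^{Z^*}\le e^{-\sqrt M}$. Moreover $e^{-\sqrt M}\mathrm{vol}(\Theta)\le e^{-n^2}V$. It follows that $V_{7K}^{Z^*}\le e^{\varepsilon k/2}V_k^{Z^*}$.

**Accuracy.** Apply Lemma 4.3 with $U=\Theta\setminus S_{7k}$. With probability $1-O(\beta)$ the output lies in $S_{7k}$. By (b) and (R1), its error is then $O(\alpha)$. Rescaling $\varepsilon$ and $\beta$ by constants proves the theorem when $\ell=\log(1/\delta)$.

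**Smaller $\delta$, including $\delta=0$.** Take the grid of spacing $1/B$ in $\Theta$, and let $G$ be its number of points. Run the algorithm with $\delta'=\varepsilon\beta/G$ and round its output to the grid. With probability $\beta$, output a uniformly random grid point instead.

Every grid point now has probability at least $\beta/G$. So probabilities on neighboring inputs differ by a factor of at most $e^\varepsilon+\varepsilon$, and the algorithm is $(2\varepsilon,0)$-DP. Since $\log(1/\delta')\lesssim d\log(2+R\sqrt L)+b$, the remaining case follows. ∎

### 5.2 Proof of Lemma 5.3

Write $\Delta=\Delta(\varrho)\le1/2$. Every inequality between polynomials below is certified.

**Part (a).** Let $e=X^*(\theta'-\theta_{LS})$ and $e'=X'(\theta'-\theta_{LS})$. Then $we=we'=w(r^*-r)$ and $\langle er^*\rangle=\langle e'r\rangle=0$. Therefore
$$\langle we^2\rangle=\langle te'r\rangle-\langle ter^*\rangle.$$
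Put $P=\tilde{\mathbb E}\langle we^2\rangle$. Cauchy–Schwarz, (A2) and (R2) give $P\le2\tau\sqrt{\varrho\Delta P}$. Hence
$$P\le2\varrho\tau^2,\qquad\tilde{\mathbb E}\langle te^2\rangle\le\Delta P\le\varrho\tau^2.\tag{4}$$
Also $\|z\|_*^2\le(1+\Delta)\langle ws^2\rangle\le2$. So $\|\bar\theta\|_*\le\tau\sqrt{3\varrho}+\sqrt2\,\alpha\le3$.

**A fixed direction.** From now on $\varrho=\rho$. Fix $g$ with $\|g\|_*=1$, and put $\gamma=X^*g$ and $\gamma'=X'g$. The normal equations give
$$\langle\gamma e\rangle=\langle t\gamma e\rangle-\langle t\gamma r^*\rangle+\langle t\gamma'r\rangle.$$
Together with (4), this yields
$$\tilde{\mathbb E}\langle\gamma e\rangle\le3\tau\sqrt{\rho\,\tilde{\mathbb E}\langle t(\gamma^2+\gamma'^2)\rangle}.\tag{5}$$
If $\kappa\le1$, then averaging (A4) over $\pm u$ gives, for both $v=X'u$ and $v=X^*u$,
$$\langle v^4\rangle\le(3+\kappa)\langle v^2\rangle^2+\kappa\lambda^2.\tag{6}$$

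**Part (b).** Let $\bar m=\tilde{\mathbb E}\langle t(\gamma^2+\gamma'^2)\rangle$. We claim that $\bar m\lesssim\Gamma$. If $\kappa>1$, this follows from $\bar m\le2\Delta$.

Suppose $\kappa\le1$. We have $\langle\gamma'^2\rangle\le1+\langle t\gamma'^2\rangle$ and $\langle t\gamma'^2\rangle\le1$. So (6) gives $\tilde{\mathbb E}\langle\gamma^4+\gamma'^4\rangle\le6+4\kappa+12\bar m$. By (R4), $\langle w\gamma'^4\rangle=\langle w\gamma^4\rangle\ge3-\kappa-\rho\tau^4$. Subtracting,
$$\frac{\bar m^2}{2\rho}\le\tilde{\mathbb E}\langle t(\gamma^4+\gamma'^4)\rangle\le6\kappa+2\rho\tau^4+12\bar m.$$
This proves the claim.

By (5) and the choice of $\alpha$, we get $\tilde{\mathbb E}\langle\gamma e\rangle\le\alpha$ for every unit $g$. Hence $\|\bar\theta\|_*\le\alpha+\sqrt2\,\alpha$.

**Part (c).** Let $g$ be typical. Put
$$a=X^*(g-z),\qquad a'=X'(g-z),\qquad q=\langle wa^2\rangle.$$
Then $wa=wa'=w(\gamma-s)$, $\gamma'=a'+s$ and $q\le4$. Since $\langle w\gamma s\rangle\le1-q/2$ and $\langle ta^2\rangle\le q/2$,
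$$(g,z)_*=\langle w\gamma s\rangle+\langle t\gamma(\gamma-a)\rangle\le1-q/4+2\rho\tau^2.\tag{7}$$

Let $m_p=\langle t(a^p+a'^p)\rangle$ and $\bar q=\tilde{\mathbb E}q$. We will show that
$$\tilde{\mathbb E}m_2\lesssim\Gamma(\bar q+\lambda)+\rho.\tag{8}$$
Assume this for the moment. Since $\langle t(\gamma^2+\gamma'^2)\rangle\le3\rho\tau^2+2m_2$, inequalities (5), (7) and (8) give
$$(g,\bar\theta)_*\le\alpha(1-\bar q/4)+\tilde O\Big(\rho+\sqrt{\rho\Gamma(\bar q+\lambda)}\Big).$$
By the choice of $\alpha$, the last term is at most $\frac\alpha{20}(\lambda+\sqrt{\lambda\bar q})$. Part (c) follows by AM–GM.

It remains to prove (8). If $\kappa>1$, it follows from $m_2\le2\Delta q$. Suppose $\kappa\le1$. Apply (A4) to $(X',z)$ with $u=g-z$, and to $(X^*,g)$ with $u=z-g$. Add the two inequalities.

On the left, the unchanged records cancel, because $w(2a^4+2(s-\gamma)a^3)=0$. The polynomial $x^4/2+2sx^3+14s^4$ is a nonnegative binary form, hence a sum of squares. So what remains on the left is at least $m_4/2-C\rho\tau^4$.

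On the right, $\langle a^2\rangle$ and $\langle a'^2\rangle$ are at most $2q\le8$. Furthermore,
$$\langle a'^2+2sa'\rangle=\langle(a'+s)^2\rangle-1\le\langle t(a'+s)^2\rangle,$$
$$\langle a^2-2\gamma a\rangle=\langle(\gamma-a)^2\rangle-1\le\langle t(\gamma-a)^2\rangle.$$
Therefore $m_4/2\le48m_2+8\kappa(q^2+\lambda^2)+C\rho\tau^4$. Now use $m_2^2\le2\rho m_4$ and $48m_2\le m_2^2/(8\rho)+C\rho$ to obtain
$$m_2^2\le C\rho\kappa\,(q^2+\vartheta^2),\qquad\text{where }\vartheta^2=\lambda^2+\rho\tau^4/\kappa.\tag{9}$$

We take the square root of (9) with Lemma 5.4 below. Let $c=|\tilde\gamma-\tilde s|$ and $Q=\langle c^2\rangle$ be as in that lemma. The rounding errors are at most $1/n$, and $c\le2\tau$. Using (6) for the last inequality, we get
$$q\le2Q+8/n^2,\qquad Q\le2q+C\rho\tau^2,\qquad\langle c^4\rangle\le8\langle a^4\rangle+C\rho\tau^4\le C_1(Q^2+\vartheta^2)$$
for an absolute constant $C_1$. Lemma 5.4 with $Y=m_2/\sqrt{C\rho\kappa}$ gives $\tilde{\mathbb E}m_2\lesssim\sqrt{\rho\kappa}\,(\bar q+\rho+\vartheta)$. This implies (8). ∎

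### 5.3 Square Roots in Sum-of-Squares

We now define (A5). The construction borrows the use of expander walks to amplify bias, as in [Ta17].

**Rounding.** Let $\mathbb G=\frac1n\mathbb Z\cap[-\tau,\tau]$. For each $i$ and each $x\in\mathbb G$, introduce a variable $e_{ix}$, with $e_{ix}e_{ix'}=\mathbf 1[x=x']e_{ix}$ and $\sum_xe_{ix}=1$. Put $\tilde s_i=\sum_xxe_{ix}$, and require $(s_i-\tilde s_i)^2\le n^{-2}$. Every function of $\tilde s_i$ is then a linear form in the $e_{ix}$. Every pointwise inequality between such functions is certified.

**Hashing.** The *scales* are the numbers $h=2^j/n$, from $1/n$ up to the first one that exceeds $2\tau$. At scale $h$, cut $\mathbb G$ into intervals of $hn$ consecutive points, with a uniformly random offset. Label the intervals by a uniformly random row of a Hadamard matrix. This defines a polynomial-size family $\mathcal F_h$ of functions $\psi:\mathbb G\to\{\pm1\}$ with
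$$\mathbb E_\psi\,\psi(x)\psi(y)=(1-|x-y|/h)_+.$$

Fix an explicit constant-degree expander on $\{1,\dots,n\}\times\mathcal F_h$. Let $P$ be its walk matrix and $\Pi$ the projection onto the constants. We require $\|P-\Pi\|\le\mu=1/(36C_1)$.

For each walk $W$ in $P^2$ with at most $J=C\log n$ vertices, introduce a variable $\zeta_W$. Require $\zeta_\emptyset=1$ and $\zeta_W^2=1$. When the vertex $\nu=(i,\psi)$ extends $W$, require $\zeta_{W\nu}=\zeta_W\,\psi(\tilde s_i)$. There are $n^{O(1)}$ such variables in total.

**Lemma 5.4.** Let $\tilde\gamma\in\mathbb G^n$ be a rounding of a fixed vector $\gamma\in[-\tau,\tau]^n$. Put $c=|\tilde\gamma-\tilde s|$ and $Q=\langle c^2\rangle$, and let $\vartheta\ge1/n$. Suppose $\tilde{\mathbb E}$ satisfies (A5) and constraints that certify
$$Y\ge0,\qquad Y^2\le Q^2+\vartheta^2,\qquad\langle c^4\rangle\le C_1(Q^2+\vartheta^2).$$
Then $\tilde{\mathbb E}Y\lesssim\tilde{\mathbb E}Q+\vartheta$.

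*Proof.* For each scale $h$ we construct a polynomial $p_h$ of constant degree, with $0\le p_h\le1$ certified, such that
$$h^2\,\tilde{\mathbb E}p_h\lesssim\tilde{\mathbb E}Q+\vartheta,\qquad\tilde{\mathbb E}(1-p_h)Q^2\lesssim h^2\,\tilde{\mathbb E}Q+\vartheta^2.\tag{10}$$
At the smallest scale take $p_h=1$, and at the largest take $p_h=0$.

*The multipliers.* Fix an intermediate scale. For $\nu=(i,\psi)$, put $\chi_\nu=\psi(\tilde s_i)\psi(\tilde\gamma_i)$, and let $G=\mathrm{diag}(\chi)$. The mean of $\chi$ is $\bar\chi=\langle(1-c/h)_+\rangle$.

Put $\chi_W=\zeta_W\prod_{(i,\psi)\in W}\psi(\tilde\gamma_i)$. Then $\chi_W^2=1$ and $\chi_{W\nu}=\chi_W\chi_\nu$. Let $F_j(\nu)$ be the average of $\chi_W$ over walks with $j$ vertices that end at a random $P$-neighbor of $\nu$. The vector $F_j$ is *linear* in the variables. By the equations, $F_0=\mathbf 1$ and $F_{j+1}=PGPF_j$.

Let $\sigma_j=\|F_j\|^2$, in the norm given by the uniform probability measure. Then $0\le\sigma_j\le1$. We have
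$$PGP=\bar\chi\,\Pi+(P-\Pi)GP+\Pi G(P-\Pi),$$
and $G$ preserves norms. Hence
$$\sigma_{j+1}\le\big((1+\mu)\bar\chi^2+(1+1/\mu)4\mu^2\big)\sigma_j\le(\bar\chi+9\mu)\sigma_j.\tag{11}$$

*The second bound in (10).* Let $I=\mathbf 1[c\ge h]$, so that $\langle I\rangle\le1-\bar\chi$. By Cauchy–Schwarz,
$$Q^2\le2\langle(1-I)c^2\rangle^2+2\langle Ic^2\rangle^2\le2h^2Q+2C_1(1-\bar\chi)(Q^2+\vartheta^2).$$
Taking $C_1\ge1$, this gives $\bar\chi Q^2\le(1-\frac1{2C_1})Q^2+h^2Q+\vartheta^2$. Combining with (11),
$$\tilde{\mathbb E}\sigma_{j+1}Q^2\le\Big(1-\frac1{4C_1}\Big)\tilde{\mathbb E}\sigma_jQ^2+h^2\,\tilde{\mathbb E}Q+\vartheta^2.$$
This is a recursion between numbers, and each step is proved in constant degree. Since $Q\le4\tau^2$, it yields $\tilde{\mathbb E}\sigma_JQ^2\le C(h^2\tilde{\mathbb E}Q+\vartheta^2)$. Set $p_h=(1-\sigma_J)^2$. The second bound follows from $1-p_h\le2\sigma_J$.

*The first bound in (10).* We have $1-\chi_{W\nu}\le(1-\chi_W)+(1-\chi_\nu)$, and every vertex of a random walk is uniformly distributed. So the mean $\bar F$ of $F_J$ satisfies $1-\bar F\le J(1-\bar\chi)$. Therefore
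$$1-\sigma_J\le2(1-\bar F)\le2J\langle c\rangle/h.$$
Squaring gives $h^2p_h\le4J^2Q$.

*Summing over scales.* Let $\pi_h=p_h(1-p_{2h})$. Since $\pi_h\ge p_h-p_{2h}$, we have $\sum_h\pi_h\ge1$. By Cauchy–Schwarz and (10),
$$(\tilde{\mathbb E}\pi_hY)^2\le\tilde{\mathbb E}p_h\cdot\big(\tilde{\mathbb E}(1-p_{2h})Q^2+\vartheta^2\big)\lesssim(\tilde{\mathbb E}Q+\vartheta)^2.$$
There are $O(\log n)$ scales, and summing over them finishes the proof. ∎

## Appendix A: Feasibility and Concentration Bounds

Let $\xi$ be an $n\times d$ standard Gaussian matrix with rows $\xi_i$, where $n\ge d$. Colons denote the Wick product, that is, the projection of a product of $q$ Gaussians onto the $q$-th Hermite space.

### A.1 Graph Matrices

We use the following form of the graph-matrix bound of [AMP16].

Fix a bipartite multigraph with $q=O(1)$ edges and no isolated vertices, together with two vertex sets $U_1,U_2$. Each vertex $v$ has $n_v$ admissible labels. These are row indices of $\xi$ on one side of the graph and column indices on the other. For any set $\mathcal I$ of labelings, put
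$$Y=\sum_{\sigma\in\mathcal I}\ :\!\prod_{uv\text{ edge}}\xi_{\sigma(u)\sigma(v)}\!:\ e_{\sigma(U_1)}e_{\sigma(U_2)}^\top .$$
A *separator* is a vertex set that meets every path from $U_1$ to $U_2$.

**Lemma A.1.** With probability $1-n^{-10}$, we have $\|Y\|^2\lesssim\max_S\prod_{v\notin S}n_v$, where $S$ ranges over separators.

*Proof.* Write $\xi=q^{-1/2}\sum_e\xi^{(e)}$, with one independent copy for each edge. Let $Y'$ be the same sum with $\xi^{(e)}$ used on edge $e$. Then $Y=q^{q/2}\,\mathbb E[Y'\mid\xi]$, so $\mathbb E\|Y\|\le C\,\mathbb E\|Y'\|$.

The iterated noncommutative Khintchine inequality [BLNV24] bounds $\mathbb E\|Y'\|$ by $O(\log^{q/2}n)$ times the largest norm of a flattening of the coefficient tensor. A flattening assigns the index of each edge to the rows or to the columns. All coefficients are nonnegative, so we may enlarge $\mathcal I$ to the set of all labelings.

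Let $S$ be the set of vertices whose labels then occur in both the row index and the column index. This set is a separator. The flattening is a direct sum of all-ones blocks, each with $\prod_{v\notin S}n_v$ entries. This bounds $\mathbb E\|Y\|$, and Gaussian hypercontractivity gives the tail bound. ∎

### A.2 Good Matrices

Put $S=\frac1n\xi^\top\xi-I$ and $H=\frac1n\sum_i:\!\xi_i^{\otimes4}\!:$. Let $\Psi$ be the $n\times d^2$ matrix with rows $(\xi_i\xi_i^\top-I)/\sqrt n$.

**Lemma A.2.** With probability at least $1/2$, all of the following hold.

- **(G1)** $\|S\|\le C\sqrt{d/n}$. For all $c\in[0,1]^n$ and all unit vectors $u$,
$$\Big\|\sum_ic_i\xi_i\xi_i^\top\Big\|\le C\Big(d+\big(1+\sum_ic_i\big)\log n\Big),\qquad\langle\min\{(\xi u)^4,\tau^4\}\rangle\ge3-C\tau^3\sqrt{d/n}.$$
- **(G2)** For every $\varrho\le1$, the inequality $\langle t(\xi u)^2\rangle\le\tilde O\big(d/n+\sqrt\varrho\,(1+d^2/n)^{1/4}\big)\|u\|^2$ is $\varrho$-certified.
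- **(G3)** If $n\ge d^2$, then $\|\Psi\|\lesssim1$, and $\|H\|\lesssim d/\sqrt n$ as a $d^2\times d^2$ matrix.
- **(G4)** There is a symmetric convex set $\mathcal G$ of $N(0,8I/d)$-measure at least $1-n^{-3}$ such that each $g\in\mathcal G$ satisfies $\|\xi g\|_\infty\le\tau/2$. If $n\ge d^2$, then each $g\in\mathcal G$ also has a certificate of
$$\|H(g,u,u,\cdot)\|^2\le\tilde O(d^{3/2}/n)\|u\|^4.$$

*Proof.* **(G1).** The first two bounds follow from the Gaussian singular-value inequality, with a union bound over sets of rows and convexity in $c$. The third follows from symmetrization and contraction, since $\min\{x^4,\tau^4\}$ is $4\tau^3$-Lipschitz.

**(G2).** Let $m=\varrho n$ and $A_i=\xi_i\xi_i^\top-I$. Put $\mathbf M=\sum_it_iA_i$ and $\mathbf N=\sum_{i\ne j}t_it_jA_iA_j$. Then
$$\|\mathbf N\|_F^2=\sum_{i_1\ne i_2,\ i_3\ne i_4}t_{i_1}t_{i_2}t_{i_3}t_{i_4}\,\mathrm{tr}(A_{i_1}A_{i_2}A_{i_3}A_{i_4}).$$

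The terms with four distinct indices sum to $(t\otimes t)^\top Y(t\otimes t)$, where $Y$ has rows $(i_1,i_3)$ and columns $(i_2,i_4)$. The graph of $Y$ is an $8$-cycle, and a separator must cut its four arcs. A row vertex of $\xi$ cuts two arcs, and a column vertex cuts one. So $\|Y\|^2\lesssim n^4d^4/\min\{n^2,d^4\}$.

For the other terms, use inclusion–exclusion over the four single coincidences and the two double coincidences. Let $\mathcal L_j$ be the linear map $c\mapsto\sum_{i\ne j}c_iA_iA_j$. Each single coincidence contributes at most $\sum_jt_j\|\mathcal L_jt\|_F^2$. Each double coincidence is bounded on both sides by $\sum_{i\ne j}t_it_j\|A_iA_j\|_F^2$. Both expressions are at most $m^2\max_j\|\mathcal L_j\|^2$.

The graph of $\mathcal L_j$ is a path on five vertices, with $d,n,d,1,d$ labels. Every separator contains one of the first two vertices, so $\|\mathcal L_j\|^2\lesssim nd^2$.

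We have certified $\|\mathbf N\|_F^2\le U^4$ for some $U^4\lesssim m^2(nd^2+n^2)$. By AM–GM, $u^\top\mathbf Nu\le U^2\|u\|^2$. Let $d'=\max_i\|\xi_i\|^2\lesssim d$. Since $A_i^2\preceq d'A_i+(d'+1)I$,
$$\|\mathbf Mu\|^2\le d'\,u^\top\mathbf Mu+\big(U^2+(d'+1)m\big)\|u\|^2.$$
Take $\Lambda=d'+U+\sqrt{(d'+1)m}$ and use $2u^\top\mathbf Mu\le\|\mathbf Mu\|^2/\Lambda+\Lambda\|u\|^2$. This gives $u^\top\mathbf Mu\le2\Lambda\|u\|^2$, which proves (G2).

**(G3).** Apply Lemma A.1 to stars with two and with four leaves. For $n\ge d^2$ it gives $n\|\Psi\|^2\lesssim n$ and $\|nH\|^2\lesssim nd^2$.

**(G4).** Let $\mathcal G$ be the set of all $g$ that satisfy the stated conditions. It is symmetric and convex. By Fubini and Markov, it suffices to verify the conditions with probability $1-n^{-5}$ for each fixed $g$ with $\|g\|\le C\sqrt{\log n}$.

The first condition is a Gaussian tail bound. For the second, rotate and rescale so that $g=e_1$. Write
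$$nH(g,u,u,\cdot)=\sum_iP_i,\qquad P_i=\ :\!\xi_{i1}(\xi_i^\top u)^2\xi_i\!:.$$
Expanding the Wick product certifies $\|P_i\|^2\lesssim d\,((\xi_i^\top u)^4+\|u\|^4)$. The bound on $\Psi$ then gives $\sum_i\|P_i\|^2\lesssim nd\|u\|^4$.

The cross terms are $\sum_{i\ne j}P_i^\top P_j=(u\otimes u)^\top Y(u\otimes u)$, where each side takes one copy of $u$ from $P_i$ and one from $P_j$. The graph has two vertices with $n$ labels, five with $d$ labels, and one with a single label. It has two disjoint paths between the sides, and both avoid the single-label vertex. Hence $\|Y\|^2\lesssim n^2d^3$, as required. ∎

### A.3 Proof of Lemma 5.2

By Gaussian isoperimetry, with probability $1-\beta/2$ the whitened uncorrupted design equals $\xi+E$, where $\xi$ satisfies (G1)–(G4) and $\|E\|_F^2\le Cb$. Set to zero the rows of $E$ whose norm exceeds $1$. There are at most $Cb\le k/2$ of them.

Let $\bar\xi=\xi+E$ be the resulting matrix. Put $X^*=\bar\xi\,\Sigma_+^{1/2}$ and $y^*=X^*\theta_++\zeta$, where $\zeta$ is the original noise vector. Since $\eta n\le k/2$, this dataset is within distance $k$ of the input. Bars denote quantities computed from $\bar\xi$. In particular, $\|\bar S\|\le C\sqrt{(d+b)/n}$.

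**(R1), (R2) and (R4).** The noise is independent of $X^*$, so (R1) follows from Gaussian norm bounds. Given $X^*$, the residual $r^*$ is a centered Gaussian vector with covariance at most $2I$. A union bound over sets of size $\varrho n$, followed by the Selector Lemma, gives the first inequality of (A2). These events hold with probability $1-\beta/2$.

The second inequality of (A2) follows from (G2), using
$$\langle t(\bar\xi u)^2\rangle\le2\langle t(\xi u)^2\rangle+\frac{Cb}n\|u\|^2,\qquad\|u\|^2\le2\langle(t+w)(\bar\xi u)^2\rangle,$$
and rearranging. Property (R4) follows from (G1) and the Lipschitz bound on $\min\{x^4,\tau^4\}$.

**(R3).** In whitened coordinates, a uniform point of the sphere is $g=(I+\bar S)^{-1/2}g_0/\|g_0\|$, with $g_0$ standard Gaussian. The event $\|g_0\|\ge\sqrt d/2$ is independent of $g$ and has probability at least $1/2$. On this event, $g\notin\mathcal G$ implies $2(I+\bar S)^{-1/2}g_0/\sqrt d\notin\mathcal G$. The latter vector has covariance at most $8I/d$. By Anderson's inequality, $\Pr[g\notin\mathcal G]\le2n^{-3}$.

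Fix such a $g\in\mathcal G$. It has $\|g\|\le\sqrt2$, so it satisfies (A3). It remains to check (A4) when $\kappa\le1$, in which case $n\ge d^2$. Define
$$\mathcal K(g,u)=\langle(\xi g)(\xi u)^3\rangle-3\langle(\xi g)(\xi u)\rangle\langle(\xi u)^2\rangle.$$
For every matrix $\xi$, direct expansion gives
$$\mathcal K(g,u)=(g\otimes u)^\top\big[\Psi^\top\Psi-2I-2I\otimes S-2S\otimes I-3S\otimes S\big](u\otimes u),$$
$$\mathcal K(g,u)=H(g,u,u,u)-3(g^\top Su)(u^\top Su).$$

We have $\sum_i\xi_i\xi_i^\top\otimes E_iE_i^\top\preceq(\sum_i\|E_i\|^2\xi_i\xi_i^\top)\otimes I$ and $\sum_i\|E_i\|^4\le Cb$. So (G1) gives $\|\bar\Psi-\Psi\|\lesssim\sqrt{(d+b)/n}$. The two identities then show that
$$\bar{\mathcal K}(g,u)=H(g,u,u,u)+(g\otimes u)^\top N'(u\otimes u),\qquad\|N'\|\lesssim\sqrt{(d+b)/n}.$$

By (G3), the inequality $\bar{\mathcal K}(u,u)\le\frac\kappa8\|u\|^4$ is certified. By (G4), $\bar{\mathcal K}(g,u)=u^\top T(u)$ for a vector $T$ of quadratic forms, and $\|T(u)\|^2\le c^2\|u\|^4$ is certified for some $c\lesssim(d^{3/4}+\sqrt b)/\sqrt n$.

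Since $\lambda\ge\min\{1,(\sqrt d+b)/d\}$, we have $c\le\kappa\sqrt\lambda/16$. Hence
$$2\bar{\mathcal K}(g,u)\le c\sqrt\lambda\,\|u\|^2+\frac c{\sqrt\lambda}\|u\|^4\le\frac\kappa8\big(\|u\|^4+\lambda^2\big).$$
Adding the two bounds and using $\|u\|^4\le4\langle(\bar\xi u)^2\rangle^2$ gives (A4). ∎

## Appendix B: Lower Bounds

The symbols $\rho,\Delta,\lambda,\mu,\sigma$ take new meanings in this appendix.

### B.1 A Hard Testing Problem

For $\rho,\Delta\in(0,1)$, put $a=\sqrt{\Delta/\rho}$ and $m=\sqrt{\rho\Delta/(64\log n)}$. We define a pair $(u,y)$ with $y\sim N(0,1)$. If $|y|>2\sqrt{\log n}$, let $u$ be an independent standard Gaussian. Otherwise let $u=\sqrt{1-\Delta}\,g+W$, where $g$ is an independent standard Gaussian.

With probability $1-\rho$ we take $W=my$. With probability $\rho$ we draw $W$ from a two-point law on $[-2a,2a]$. This law is chosen so that, given $y$, the first three moments of $W$ are $0,\Delta,0$.

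Such a law exists. Since $|my|\le\rho a/4$, it must have mean at most $a/4$ in absolute value, variance $V\in[\frac78a^2,a^2]$, and third central moment $\mu_3$ with $|\mu_3|\le\frac78a^3$. We take its centered atoms to be the roots of $x^2-(\mu_3/V)x-V$, which have absolute value below $1.7a$.

The *clean* law is $u=my+\sqrt{1-\Delta}\,g$. Under it, $u$ has variance $\sigma^2=1-\Delta+m^2\le1$. Moreover, $y$ is $\mu u$ plus independent Gaussian noise of variance at most $1$, where $\mu=m/\sigma^2$. The two laws can be coupled to differ with probability at most $\rho+2n^{-2}$.

Let $p=\lfloor d/2\rfloor$ and $\lambda=d^{1/4}/\log n$. An instance of the testing problem consists of $n$ pairs $(x_i,y_i)\in\mathbb R^p\times\mathbb R$ and one extra vector $h\in\mathbb R^p$.

- **Null:** all entries are independent standard Gaussians.
- **Planted:** $v$ is a uniform unit vector. Given $v$, the pairs are independent, $(v^\top x_i,y_i)$ has the law above, and the rest of $x_i$ is standard Gaussian. Independently, $h\sim N(\lambda v,I)$.

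Put $\Delta_0=(\rho^2d^2/n)^{1/4}/\log^2n$.

**Lemma B.1.** Suppose $n\rho^2\ge1$ and $\Delta\le2\Delta_0$. Then the projection of the likelihood ratio onto polynomials of degree at most $\log^2n$ has norm $1+o(1)$ under the null.

*Proof.* Let $c_j(y)=\mathbb E[\mathrm{He}_j(u)\mid y]/\sqrt{j!}$. Then $c_1=c_2=c_3=0$. For $|y|\le2\sqrt{\log n}$ we have $\mathbb E[\mathrm{He}_j(u)\mid y]=\mathbb E(W+i\sqrt\Delta\,g)^j$, and for other $y$ all $c_j$ with $j\ge1$ vanish. For $j\ge4$, we have $\mathbb E|W|^j\le2\rho(2a)^j$ and $\Delta^{j/2}\le\rho a^j$. Hence $|c_j(y)|\le\rho(Ca)^j$.

We allow arbitrary dependence on the labels, which only increases the norm. By Hermite orthogonality, the squared norm is the expectation of the degree-$\log^2n$ truncation in $z$ of
$$e^{\lambda^2z}\Big(1+\sum_{j\ge4}\mathbb E[c_j(y)^2]\,z^j\Big)^n,$$
where $z$ is the inner product of two independent uniform unit vectors.

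All coefficients are nonnegative, and $\mathbb Ez^j\le(\log n/\sqrt p)^j$ for $j\le\log^2n$. So the squared norm is at most
$$\exp\Big(\frac{\lambda^2\log n}{\sqrt p}+n\rho^2\sum_{j\ge4}\Big(\frac{Ca^2\log n}{\sqrt p}\Big)^j\Big).$$
Finally, $a^2\log n/\sqrt p=O((n\rho^2)^{-1/4}/\log n)$, so the exponent is $o(1)$. ∎

**Hypothesis B.2.** Suppose $d\le n\le d^{O(1)}$, $1-\Delta\ge d^{-O(1)}$, and the conditions of Lemma B.1 hold. Then no polynomial-time test for this problem has both error probabilities below $1/10$.

This is the prediction of the low-degree method [Hop18, KWB19]. We assume it only for this family of problems.

We use two choices of $\Delta$, both at most $2\Delta_0$.

- **Case I: $\Delta_0\ge1/2$.** Choose $\Delta$ so that $1-\Delta=m^2$. Then $\sigma\mu=1/\sqrt2$.
- **Case II: $\Delta_0<1/2$.** Choose $\Delta=\Delta_0$. Then $\sigma\mu\ge m$.

### B.2 Proof of Theorem 1.3

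**Parameters.** Let $\omega=\log^{10}d$, $n=\lfloor N/\omega\rfloor$ and $\rho=\bar\ell/(3200\,\varepsilon n)$. The two terms of $N$ are at most $(\bar\ell/\sqrt d)^{2/3}N_0$ and $(\bar\ell/\sqrt d)^{2/7}N_0$. Since $N\ge\omega^2N_0$, it follows that $\bar\ell\ge\omega^3\sqrt d$.

If the first term attains the maximum, then $\rho^2d^2/n=\Theta(\omega^3)$. We are then in Case I, and $n\rho^2\ge1$.

If the second term attains the maximum, then
$$\frac d{\varepsilon n}\Big(\frac{\rho^2d^2}n\Big)^{1/4}=\Theta(\omega^{7/4}\alpha^2).$$
Since $n\ge N_0$, we have $\alpha^2\ge\frac d{\varepsilon n}\sqrt{d/n}$, so again $n\rho^2\ge1$. In Case II, the display also gives $m^2\ge\alpha^2\bar\ell/d$.

In all cases, therefore, Lemma B.1 applies and
$$\sigma\mu\ge\tfrac12\,\alpha\sqrt{\bar\ell/d}.\tag{12}$$

**The test.** Suppose $\mathcal M$ is an algorithm of the kind the theorem excludes. Draw $g_i\sim N(0,\sigma^2I_{d-p})$, a Haar orthogonal matrix $O$, and $\theta_0\sim N(0,\mu^2I_d)$. Run $\mathcal M$ on the pairs
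$$\tilde x_i=O(x_i,g_i),\qquad\tilde y_i=y_i+\theta_0^\top\tilde x_i.$$
Let $\hat\theta$ be its output, and write $O^\top(\hat\theta-\theta_0)=(\varphi,\varphi')$ with $\varphi\in\mathbb R^p$. Answer "null" exactly when
$$\|\varphi\|^2+\sigma^2\|\varphi'\|^2\le\alpha^2\qquad\text{and}\qquad|h^\top\varphi|\le3\alpha.\tag{13}$$

**The null case.** The input to $\mathcal M$ is an uncorrupted instance with parameter $\theta_0$ and covariance at most $I$. With probability $1-o(1)$, we have $\|\theta_0\|\le R$. The first condition in (13) is the accuracy guarantee of $\mathcal M$, and $h$ is independent of $\varphi$. So the test answers "null" with probability at least $0.98$.

**The planted case.** Let $\tilde v=O(v,0)$ and $\theta_1=\theta_0+\mu\tilde v$. Let $\Pi$ be the projection onto $O(\mathbb Rv\oplus\mathbb R^{d-p})$. With probability $1-o(1)$, the input to $\mathcal M$ is within distance $2\rho n$ of the coupled dataset $Z$ built from the clean law.

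The dataset $Z$ follows a linear model with covariance $I-(1-\sigma^2)\Pi$ and parameter $\theta_1$. Its law depends only on $(\Pi,\theta_1)$. Given $\Pi$, the vector $\tilde v$ is uniform on the unit sphere of a space of dimension at least $d/2$. Consider the event
$$\mathcal E:\qquad|\tilde v^\top(\hat\theta-\theta_1)|>\tfrac1{10}\sqrt{\bar\ell/d}\ \|\Pi(\hat\theta-\theta_1)\|.$$

First let $\hat\theta=\mathcal M(Z)$. If $\theta_1$ were drawn from $N(0,\mu^2I)$, then $\tilde v$ would be independent of $(\hat\theta,\theta_1)$ given $\Pi$. Concentration on the sphere would give $\Pr[\mathcal E]\le2e^{-\bar\ell/400}$. The true law of $\theta_1$ is $N(\mu\tilde v,\mu^2I)$, and the density ratio has second moment $e$. By Cauchy–Schwarz, $\Pr[\mathcal E]\le3e^{-\bar\ell/800}$.

Now let $\hat\theta$ be the actual output. Group privacy over $2\rho n$ records, together with $\delta\le e^{-\bar\ell}$, gives
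$$\Pr[\mathcal E]\le e^{\bar\ell/1600}\big(3e^{-\bar\ell/800}+n\delta\big)+o(1)=o(1).$$

Suppose that $\mathcal E$ fails and the first condition in (13) holds. Then $\tilde v^\top(\hat\theta-\theta_1)=v^\top\varphi-\mu$ and $\|\Pi(\hat\theta-\theta_1)\|\le\mu+\alpha/\sigma$. By (12), $v^\top\varphi\ge\mu/2$.

Given $v$ and $\varphi$, the variable $h^\top\varphi$ is Gaussian with variance at most $\alpha^2$. Its mean is at least
$$\frac{\lambda\mu}2\ge\frac{\alpha\,\omega^{3/2}}{4\log n}.$$
So the second condition in (13) fails with probability $1-o(1)$. The test is therefore correct in both cases, which contradicts Hypothesis B.2. ∎

### B.3 The Cost of Outliers

**Proposition B.3.** Assume Hypothesis B.2. Let $d\le n\le d^{O(1)}$ and $2/\sqrt n\le\eta\le1/2$. Suppose a polynomial-time algorithm, private or not, solves Problem 1.1 with $L=1$ and $R=n$ to error $\alpha\le1/3$ with probability $0.99$. Then
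$$n\ge\tilde\Omega\big(\eta^2d^2+\eta^6d^2/\alpha^8\big).$$

The first term is the bound of [ABCS26].

*Proof.* Take $\rho=\eta/2$, pad the covariates with standard Gaussian coordinates, and ignore $h$. Under the null, the output has norm at most $\alpha$ with probability $0.99$.

With probability $1-o(1)$, the planted sample is an $\eta$-corruption of a clean sample with parameter $\mu v$. The output then has norm at least $\mu-\alpha/\sigma$ with probability $0.99$. So the norm of the output distinguishes the two cases unless $\alpha\ge\sigma\mu/2$.

Since $\alpha\le1/3$, this excludes Case I. Hence $\Delta_0<1/2$ and $\alpha\ge m/2$, and these are the two claimed bounds. ∎
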